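# The non-abelian Hodge correspondence over the field of definition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be a subfield of $\mathbb C$, for instance a number field. Let $\bar X$ be a smooth projective $k$-variety of any dimension with a simple normal crossing divisor $D$. We construct a $k$-linear tensor equivalence between semistable logarithmic flat bundles and semistable logarithmic Higgs bundles on $(\bar X,D)$, with vanishing Chern classes and arbitrary residues. It preserves fibers, residues and cohomology, commutes with all pullbacks, and is Galois equivariant over $\bar k$. In particular the De Rham and Dolbeault fundamental groups of a smooth projective variety, which Simpson identified over $\mathbb C$, are already isomorphic over $k$.

**Contents**

1. Introduction
2. Preliminaries on Hodge theory
3. Constructions of universal objects
4. The formal De Rham–Dolbeault correspondence over $k$
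5. Construction of the equivalence and its properties

## 1. Introduction

By the work of Corlette and Simpson [Cor88, Sim92], flat bundles on a smooth complex projective variety form a tensor category equivalent to that of semistable Higgs bundles with vanishing Chern classes. With logarithmic poles, the polystable objects correspond by [Sim90, Moc09], and their moduli spaces are compared in [BBT24, Tra26a]. Tran [Tra26b] recently extended the logarithmic correspondence to non-polystable objects, for curves and nilpotent residues.

Both categories make sense over any field of definition of the variety, but the harmonic correspondence does not. Take a non-torsion line bundle $L$ of degree zero on an elliptic curve, both defined over $\mathbb Q$. The Higgs bundle $(L,0)$ corresponds to the unitary connection on $L_{\mathbb C}$. By a theorem of Bertrand and Bost–Künnemann [BK09, §3], this connection is not defined over $\bar{\mathbb Q}$. We show that the two categories are nevertheless equivalent over the field of definition, compatibly for all varieties.

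Let $k$ be a field with an embedding into $\mathbb C$. Every field of characteristic zero and cardinality at most that of the continuum has one; examples are number fields, $\mathbb Q_p$ and $\mathbb C(\!(z)\!)$. A *pair* $(\bar X,D)$ is a smooth projective connected $k$-scheme, not necessarily geometrically connected, with a simple normal crossing divisor. Put $X=\bar X\setminus D$. A morphism of pairs is a $k$-morphism $f:\bar Y\to\bar X$ with $f(Y)\subset X$.

Write $\mathsf{Conn}(\bar X,D)$ and $\mathsf{Higgs}(\bar X,D)$ for the categories of logarithmic flat bundles and logarithmic Higgs bundles which, over $\bar k$, are slope semistable with vanishing Chern classes in $\mathbb Q_\ell$-cohomology. When $D=\emptyset$, the first is the category of all flat bundles. A Griffiths transverse filtration by subbundles is *gr-semistable* if its associated graded lies in $\mathsf{Higgs}(\bar X,D)$.

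**Theorem 1.1.** *For all pairs over $k$ there are $k$-linear exact tensor equivalences*
$$\Phi:\mathsf{Conn}(\bar X,D)\longrightarrow\mathsf{Higgs}(\bar X,D),$$
*and natural tensor isomorphisms $\iota_x:E_x\simeq\Phi(E)_x$ of the fibers at closed points $x\in\bar X$, with the following properties.*

1. *For every morphism of pairs $f$ there is a natural isomorphism $\Phi(f^*E)\simeq f^*\Phi(E)$ compatible with the $\iota_x$.*
2. *For $x\in D$, the map $\iota_x$ carries the residues of the connection to those of the Higgs field.*
3. *There are natural isomorphisms $H^i_{\mathrm{DR}}(\bar X,D;E)\simeq H^i_{\mathrm{Dol}}(\bar X,D;\Phi(E))$ for all $i$.*
4. *The $\iota_x$ identify the gr-semistable filtrations $F$ of $E$ with those of $\Phi(E)$, and induce isomorphisms $\mathrm{gr}_FE\simeq\mathrm{gr}_F\Phi(E)$.*

*For $k=\mathbb C$ there is a canonical choice of $\Phi$. It sends the Deligne extension $\bar V$ of an admissible variation of mixed Hodge structure with unipotent local monodromy to $\mathrm{gr}_F\bar V$.*

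A map of bundles is determined by its fibers, so the isomorphisms in (1) are unique and compatible with composition.

**Corollary 1.2.**

1. *For $x\in\bar X(k)$, the Tannaka groups of $\mathsf{Conn}(\bar X,D)$ and $\mathsf{Higgs}(\bar X,D)$ at $x$ are isomorphic over $k$, naturally in the pointed pair.*
2. *$\Phi$ extends to an equivalence over $\bar k$ which commutes with $\mathrm{Gal}(\bar k/k)$.*
3. *$\Phi$ restricts to an equivalence between all logarithmic flat bundles with nilpotent residues and the objects of $\mathsf{Higgs}(\bar X,D)$ with nilpotent residues.*

**Corollary 1.3.** *Every semistable vector bundle with vanishing Chern classes on a smooth projective $k$-variety can be given a flat connection defined over $k$, in such a way that all bundle maps are horizontal and the choice commutes with tensor products and pullbacks. The Hodge to De Rham spectral sequences of these connections degenerate.*

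Over $\mathbb C$, such connections were constructed by Simpson [Sim92], and they are used in [Cao19].

### 1.1. Earlier approaches

The functors of [Sim92, Moc09, Tra26b] all agree with the harmonic correspondence on polystable objects, so they do not preserve fields of definition. Our $\Phi$ is necessarily a different functor. To our knowledge, the existence of an equivalence over a number field is new even for $D=\emptyset$.

The closest construction over $\mathbb C$ is Gaiotto's conformal limit. On a compact curve, Collier and Wentworth [CW19] use it to identify the Higgs bundles and the flat bundles that degenerate to a given stable system of Hodge bundles. Property (4) is of this kind.

We use Simpson's description of the non-abelian Hodge filtration by $t$-connections [Sim97, Sim10]. From [Tra26b] we take the strategy of degenerating along a $\mathbb G_m$-orbit, transporting formally, and algebraizing. The degeneration there uses the socle filtration, and ours uses a gr-semistable filtration. The descent to $k$ is modeled on Sullivan's proof that formality is independent of the ground field [Sul77, §12].

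### 1.2. A sketch of the proof

Every object on either side has a gr-semistable filtration. Its Rees module is a graded $t$-connection on the De Rham side and a graded Higgs bundle over $k[t]$ on the Dolbeault side. Modulo $t$ the two sides coincide. A graded module is recovered from its truncations, so it suffices to compare the two sides modulo $t^n$.

The truncated objects are representations of a groupoid on the closed points of $\bar X$, whose coordinate rings are defined over $k[t]/(t^n)$. On the Dolbeault side this groupoid is constant in $t$. On the De Rham side we show that it is flat in $t$, and that its complexification is the truncated Rees module of the mixed Hodge structure on a completed fundamental groupoid. Deligne's splitting then makes it constant over $\mathbb C$.

That splitting is transcendental. However, extending a trivialization from order $n$ to order $n+1$ amounts to solving linear equations with coefficients in $k$. They have a complex solution, so they have a solution over $k$. All pairs and all morphisms are treated in one system of equations.

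*Remark.* For $k\ne\mathbb C$ the construction involves choices. We do not claim that the isomorphisms in (3) respect cup products or pullbacks. Compatibility with transcendental extensions of $k$ is impossible, by Proposition 5.3.

## 2. Preliminaries on Hodge theory

### 2.1. Gr-semistable filtrations

Write $\Omega^q=\Omega^q_{\bar X}(\log D)$. For $\epsilon\in\{0,1\}$, an *$\epsilon$-connection* is a $k$-linear map $\nabla:E\to E\otimes\Omega^1$ with $\nabla(fs)=f\nabla s+\epsilon s\otimes df$ and $\nabla^2=0$. Its cohomology $H^i(E)$ is the hypercohomology of $E\otimes\Omega^\bullet$. Until Corollary 2.4, semistability refers to a fixed ample divisor over $k$.

Let $\mathsf{Sys}$ be the category of objects $G$ of $\mathsf{Higgs}(\bar X,D)$ with a grading such that $\theta(G^p)\subset G^{p-1}\otimes\Omega^1$. Morphisms have degree zero. A bundle with an $\epsilon$-connection and a gr-semistable filtration is itself semistable with vanishing Chern classes. The converse rests on the following theorem.

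**Theorem 2.1** (Langer). *Work over an algebraically closed field of characteristic zero.*

1. *A torsion-free slope semistable sheaf with an $\epsilon$-connection has a canonical Griffiths transverse filtration whose associated graded is torsion-free and slope semistable* [Lan14, Theorem 5.5].
2. *A torsion-free slope semistable logarithmic Higgs sheaf with vanishing Chern classes is locally free. It is an iterated extension of stable Higgs bundles with vanishing Chern classes* [Lan22, Theorems 2.1, 2.2 and 2.14].

Part (1) goes back to [Sim10]; see also [LSYZ13].

We also use an elementary fact [Rin76, §1.2]:

$(*)$ Suppose that every nonzero map between members of a set $\Sigma$ of nonzero objects of an abelian category is an isomorphism. Then the iterated extensions of members of $\Sigma$ are closed under kernels and cokernels. They form a category of finite length whose simple objects are the members of $\Sigma$.

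**Lemma 2.2.** *Every object of $\mathsf{Conn}(\bar X,D)$ or $\mathsf{Higgs}(\bar X,D)$ has a gr-semistable filtration over $k$. The categories $\mathsf{Higgs}(\bar X,D)$ and $\mathsf{Sys}$ have finite length and are closed under kernels, cokernels and extensions. If $G\in\mathsf{Sys}$ is simple, then $G_{\mathbb C}$ is polystable and is semisimple as a graded object.*

*Proof.* The canonical filtration is Galois invariant, so it descends to $k$. Its associated graded is locally free by Theorem 2.1(2). The second assertion can be checked over $\bar k$, where it follows from Theorem 2.1(2) and $(*)$.

The socle of the Higgs bundle $G_{\bar k}$ is Galois invariant. It is also graded, because the $\mathbb G_m$-action defined by the grading permutes the Higgs subbundles. Hence it is all of $G_{\bar k}$, and $G_{\mathbb C}$ is polystable. Finally, the degree zero part of a retraction onto a graded subobject is again a retraction. ∎

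### 2.2. Admissible variations

Except in Corollary 2.4, the ground field from here through §3.1 is $\mathbb C$. A *variation* is an admissible graded-polarizable variation of complex mixed Hodge structure on $X$ with unipotent local monodromy. This is the same as a real variation with an action of $\mathbb C$, so results for real coefficients apply. We write $\bar V$ for the Deligne extension of $V$, and $V_x$ for its fiber at $x\in\bar X$.

**Theorem 2.3.**

1. *Variations form a rigid abelian tensor category, stable under pullback. The Hodge filtration extends to subbundles of $\bar V$, and $V\mapsto\mathrm{gr}_F\bar V$ is an exact tensor functor commuting with pullback. After a choice of local equations for the branches of $D$ at $x$, the fiber $V_x$ carries the limit mixed Hodge structure. This is a tensor functor of $V$, and the residues have type $(-1,-1)$.*
2. *The groups $H^i(X,V)$ carry functorial mixed Hodge structures. So do the groups $H^i(X,Y;V)$, for $\bar Y$ a smooth divisor transverse to $D$, compatibly with the long exact sequences. The filtered logarithmic De Rham complexes compute these groups with their Hodge filtrations, and the spectral sequences degenerate at $E_1$. The inclusion of the fixed part $H^0(X,V)$ into $V$ is a morphism of variations.*
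3. *Every morphism $\mathbb C(0)\to H^1(X,V)$ is the class of an extension of variations.*
4. *A pure variation is a direct sum of variations with irreducible underlying local systems.*
5. *For any polarization, the polystable objects of $\mathsf{Sys}$ are exactly the $\mathrm{gr}_F\bar V$ with $V$ a direct sum of pure variations.*

For (1) see [SZ85, Kas86]. For (2) see [Sai90, §§3–4], with [FFS14] for real coefficients. Part (3) follows from Saito's formalism and the vanishing of $\mathrm{Ext}^2$ for mixed Hodge structures, as in [DE22, §4]. Part (4) is [Del87, Proposition 1.13]. Part (5) is the Kobayashi–Hitchin correspondence for systems of Hodge bundles with trivial parabolic structure [Sim90, Moc06].

**Corollary 2.4.** *Over $k$, the categories $\mathsf{Sys}$, $\mathsf{Higgs}$ and $\mathsf{Conn}$ do not depend on the polarization. They are stable under tensor products, duals and pullbacks.*

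*Proof.* Membership can be checked over $\mathbb C$. By Lemma 2.2, an object of $\mathsf{Sys}$ becomes an iterated extension of polystable objects, so Theorem 2.3(1),(5) apply. For the other two categories, choose gr-semistable filtrations and pass to the associated graded. ∎

### 2.3. The Hodge grading

For a complex mixed Hodge structure $(H,W,F,\bar F)$ put
$$U_p=\sum_j\bar F^j\cap W_{p+j},\qquad H^p=F^p\cap U_p.$$
In terms of Deligne's bigrading, $U_p=\bigoplus_{a\le p}I^{a,b}$ and $H^p=\bigoplus_qI^{p,q}$. We call $H=\bigoplus H^p$ the *Hodge grading*. It splits $F$, is functorial, and is compatible with tensor products. Part (1) below is essentially an observation of Deligne [Del97].

**Lemma 2.5.** *Let $V,V'$ be variations.*

1. *The Hodge grading of $V_x$ does not depend on the local equations. The residues have degree $-1$.*
2. *For a morphism of pairs $f$, we have $(f^*V)_y=V_{f(y)}$ as graded spaces.*
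3. *A map of local systems which has degree zero as an element of $H^0(X,V^\vee\otimes V')$ preserves the gradings of all fibers and of all the cohomology groups in Theorem 2.3(2).*

*Proof.* Let $z_i$ be the local equations and $N_i$ the residues at $x$. The filtration $F$ on $V_x$ is independent of the $z_i$. So is the weight filtration, which is the relative monodromy filtration of $\sum a_iN_i$ for any $a_i>0$.

The $z_i$ enter only in $\bar F$, through the identification of $V_x$ with the multivalued flat sections by $\exp(\sum N_i\log z_i)$. Multiplying the $z_i$ by units replaces $\bar F$ by $\exp(\sum c_iN_i)\bar F$ for some constants $c_i$. The $N_i$ have type $(-1,-1)$, so they preserve the weight filtration and $U$. Hence $U$ is unchanged, which proves (1).

For (2), let $x=f(y)$ and let $w_j$ be local equations at $y$. Then $f^*z_i=u_i\prod_jw_j^{a_{ij}}$, with $u_i$ a unit and $\sum_ja_{ij}>0$. The residues at $y$ are the $\sum_ia_{ij}N_i$. So the two structures have the same Hodge and weight filtrations, and their $\bar F$ again differ by some $\exp(\sum c_iN_i)$.

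Part (3) holds because the evaluation $H^0(X,V^\vee\otimes V')\otimes V\to V'$ is a morphism of variations. ∎

## 3. Constructions of universal objects

### 3.1. The universal variation

The next proposition is a form of Hain's mixed Hodge structure on the relative completion [Hai98]. We need base points on the boundary, so we give a proof, using the universal extensions of [DE22].

**Proposition 3.1.** *Let $\mathsf V$ be a full subcategory of variations, closed under subquotients, extensions, duals and tensor products, and containing the constant variations. For $x\in\bar X(\mathbb C)$ there are an ind-object $\mathcal P_x$ of $\mathsf V$ and a morphism $e:(\mathcal P_x)_x\to\mathbb C(0)$ such that, for all $V\in\mathsf V$:*

1. *$e$ induces an isomorphism of mixed Hodge structures $H^0(X,V^\vee\otimes\mathcal P_x)\simeq V_x^\vee$;*
2. *$H^1(X,V^\vee\otimes\mathcal P_x)=0$.*

*Proof.* Let $(\mathcal P_x,e)$ ind-represent the left exact functor $V\mapsto\mathrm{Hom}_{\mathrm{MHS}}(V_x,\mathbb C(0))$. For every mixed Hodge structure $H$,
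$$\mathrm{Hom}(H,H^0(X,V^\vee\otimes\mathcal P_x))=\mathrm{Hom}(H\otimes V,\mathcal P_x)=\mathrm{Hom}(H,V_x^\vee).$$
This gives (1).

Let $\mathsf L$ be the category of local systems whose irreducible subquotients underlie objects of $\mathsf V$. By Theorem 2.3(4), it contains the local system of every object of $\mathsf V$. We claim that every $L\in\mathsf L$ embeds into such a local system.

By induction on the length and pushout, we may assume that $L$ is an extension of $S$ by $V'$, with $S,V'\in\mathsf V$. Put $H=H^1(X,S^\vee\otimes V')$. The identity of $H$ is a Hodge class in $H^1(X,(H\otimes S)^\vee\otimes V')$. By Theorem 2.3(3) it comes from an extension of variations
$$0\to V'\to V''\to H\otimes S\to0.$$
The pullback of this extension along $[L]\otimes1:S\to H\otimes S$ is $L$. Thus $L\subset V''\oplus S$, proving the claim.

Dually, every $L\in\mathsf L$ has a presentation by local systems of objects of $\mathsf V$. By (1) and left exactness, $\mathrm{Hom}_{\mathsf L}(L,\mathcal P_x)\simeq L_x^\vee$. So $\mathrm{Hom}_{\mathsf L}(-,\mathcal P_x)$ is exact.

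A class in the group of (2) is represented by an extension $L\in\mathsf L$ of $V$ by a subvariation $V'\subset\mathcal P_x$. The inclusion of $V'$ extends to $L$, so the class is zero. ∎

### 3.2. Truncated Rees modules

We return to a pair over $k$. Put $A_n=k[t]/(t^n)$ with $\deg t=-1$, and $A_n(x)=\kappa(x)\otimes_kA_n$ for a closed point $x$. Consider graded quasi-coherent $\mathcal O_{\bar X}\otimes A_n$-modules $M$ with an $A_n$-linear operator $\nabla:M^p\to M^{p-1}\otimes\Omega^1$ such that
$$\nabla(fs)=f\nabla s+\epsilon\,ts\otimes df,\qquad\nabla^2=0.$$
With maps of degree zero, they form an abelian category. Cohomology is graded by giving $M^p\otimes\Omega^q$ degree $p+q$.

Let $\mathsf T_n^\epsilon$ be the full subcategory of iterated extensions of objects of $\mathsf{Sys}$, on which $t$ acts by zero. Let $\mathsf I_n^\epsilon$ consist of the directed unions of objects of $\mathsf T_n^\epsilon$. Thus $\mathsf T_1^\epsilon=\mathsf{Sys}$ for both values of $\epsilon$. We omit the indices when they are fixed. *Flat* always means flat over $A_n$.

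For a gr-semistable filtration $F$ on $E$, put $\mathrm{Rees}(E)=\bigoplus_pF^pE$, with $t$ acting by the inclusions $F^p\subset F^{p-1}$. Then $\mathrm{Rees}(E)/t^n$ is a flat object of $\mathsf T$.

**Lemma 3.2.** *The category $\mathsf T$ has finite length, and its simple objects are those of $\mathsf{Sys}$. Both $\mathsf T$ and $\mathsf I=\mathrm{Ind}(\mathsf T)$ are closed under kernels, cokernels, extensions, pullbacks, and tensor products of flat objects.*

*Proof.* The assertions about length, kernels and cokernels follow from $(*)$ and the coherence of objects of $\mathsf T$.

For extensions in $\mathsf I$, let $0\to M'\to M\to M''\to0$ with $M',M''\in\mathsf I$. We must show that every coherent graded $\mathcal O\otimes A_n$-submodule $N_0\subset M$ lies in a subobject belonging to $\mathsf T$. Enlarge $N_0$ so that its image is a subobject $N''\in\mathsf T$ of $M''$. The map
$$N_0\to\big((N_0+M')/N_0\big)\otimes\Omega^1$$
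induced by $\nabla$ is $\mathcal O$-linear. So there is $N'\subset M'$ in $\mathsf T$ containing $N_0\cap M'$, with $\nabla N_0\subset(N_0+N')\otimes\Omega^1$. Then $N_0+N'$ is an extension of $N''$ by $N'$.

For pullbacks and tensor products, filter by powers of $t$ and use Corollary 2.4. ∎

Objects of $\mathsf I$ are $\mathcal O$-flat, and $\bar X$ is connected. So the fiber functor $M\mapsto M_x$, with values in graded $A_n(x)$-modules, is exact and faithful. It commutes with colimits, and hence has a right adjoint $R_x$. The functor $R_x$ is left exact. It commutes with direct sums, since $M_x$ is finite-dimensional for $M\in\mathsf T$. Put
$$P_x=R_x(A_n(x)),$$
and let $e:(P_x)_x\to A_n(x)$ be the counit. The ring $A_n(x)$ acts on $P_x$ by functoriality. We write $R_x^{(n)}$ and $P_x^{(n)}$ to specify $n$.

**Lemma 3.3.** *Let $Q\in\mathsf I_n^\epsilon$ be flat, let $W$ be a free graded $A_n(x)$-module, and let $Q_x\to W$ be a morphism. If the adjoint map $Q/t\to R_x^{(1)}(W/t)$ is an isomorphism, so is $Q\to R_x^{(n)}(W)$.*

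*Proof.* By adjunction, the kernel of $t$ on $R_x^{(n)}(W)$ is $R_x^{(1)}(\ker t|_W)$. Multiplication by $t^{n-1}$ identifies $Q/t$ and $W/t$ with the kernels of $t$. So our map is bijective on the kernels of $t$, and hence injective.

Let $r$ be a local section of $R_x^{(n)}(W)$ with $tr\in Q$. Since $t^{n-1}(tr)=0$, flatness gives $tr=tq$ for some $q\in Q$. Then $r-q$ is killed by $t$, so $r\in Q$. Thus $t$ is injective on the cokernel, which must vanish. ∎

### 3.3. Flatness of the universal object

On each component of $\bar X_{\mathbb C}$, let $\mathsf V$ consist of the variations $V$ such that every simple subquotient of $\mathrm{gr}_F\bar V$ is a subquotient of $G_{\mathbb C}$ for some $G\in\mathsf{Sys}$ over $k$. These categories satisfy the hypotheses of Proposition 3.1 and are stable under pullback by morphisms over $k$. We obtain $\mathcal P_\xi$ for each $\xi\in\bar X(\mathbb C)$, and extend it by zero to the other components.

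We regard sheaves on $\bar X_{\mathbb C}$ as quasi-coherent sheaves on $\bar X$. By Lemma 2.2, the simple subquotients above are direct summands of objects $G\otimes_k\mathbb C$ of $\mathsf I$. So Lemma 3.2 gives
$$\mathrm{Rees}(\bar V)/t^n\in\mathsf I_n^1\qquad\text{for all }V\in\mathsf V.$$
This holds even though the connection $\bar V$ need not be defined over $\bar k$.

**Proposition 3.4.**

1. *For $\epsilon=0$, we have $P_x^{(n)}=P_x^{(1)}\otimes_kA_n$.*
2. *For $\epsilon=1$, there is an isomorphism compatible with $e$,*
$$P_x^{(n)}\otimes_k\mathbb C\simeq\bigoplus_{\xi\mapsto x}\mathrm{Rees}(\bar{\mathcal P}_\xi)/t^n.$$
3. *In both cases $P_x^{(n)}$ is flat, and $P_x^{(n+1)}/t^n=P_x^{(n)}$.*
4. *For every $W$ we have $R_x(W)=P_x\otimes_xW$, where $\otimes_x$ denotes the tensor product over $A_n(x)$.*

*Proof.* Part (1) follows from Lemma 3.3.

For (2), let $Q$ be the right side, and put $W=A_n(x)\otimes_k\mathbb C=\bigoplus_\xi A_n\otimes_k\mathbb C$. Define $Q_x\to W$ to be $e$ on $(\mathcal P_\xi)_\xi$ and zero on $(\mathcal P_\xi)_{\xi'}$ for $\xi'\ne\xi$. Its adjoint is a map
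$$u:Q\to R_x(W)=P_x\otimes_k\mathbb C.$$
By Lemma 3.3, it suffices to show that $u$ is an isomorphism for $n=1$.

Let $G\in\mathsf{Sys}$ be simple. By Lemma 2.2 and Theorem 2.3(5), $G_{\mathbb C}=\mathrm{gr}_F\bar V$ for some $V\in\mathsf V$. For $i=0,1$, the group $\mathrm{Ext}^i(G,Q)$ is the degree zero part of $H^i(G^\vee\otimes Q)$. By Theorem 2.3(2),
$$H^i(G^\vee\otimes Q)=\bigoplus_\xi\mathrm{gr}_FH^i(X_{\mathbb C},V^\vee\otimes\mathcal P_\xi).$$
Proposition 3.1 now gives $\mathrm{Hom}(G,Q)=\mathrm{Hom}(G_x,W)$ and $\mathrm{Ext}^1(G,Q)=0$.

The first equality says that $\mathrm{Hom}(G,u)$ is bijective. So $\ker u$ has no simple subobject and vanishes. The second then shows that $\mathrm{coker}\,u$ has no simple subobject. This proves (2).

Part (3) follows from (1) and (2). In (4), the natural map $P_x\otimes_xW\to R_x(W)$ is an isomorphism for free $W$. Both sides are left exact, by (3). Every graded $A_n(x)$-module is the kernel of a map of free modules, so the map is an isomorphism for all $W$. ∎

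## 4. The formal De Rham–Dolbeault correspondence over $k$

### 4.1. The fundamental groupoid and its representations

Proposition 3.4(4) gives the following universal property.

**(U)** A morphism $M\to P_x\otimes_xW$ is the same as a map $M_x\to W$. The latter is obtained by taking the fiber at $x$ and composing with $e\otimes1$.

Put $B_{x,y}=(P_x)_y$. It is flat, with commuting actions of $\kappa(x)$ and $\kappa(y)$. By (U), the identity of $M_x$ gives a monomorphism $\rho_x:M\to P_x\otimes_xM_x$. We also obtain morphisms
$$\Delta:P_x\to P_y\otimes_yB_{x,y},\qquad\mu:P_x\otimes P_x\to P_x,$$
$$\eta:\mathcal O\otimes A_n\to P_x,\qquad f^\#:f^*P_{f(y)}\to P_y.$$
Here $\Delta=\rho_y$, while $\mu,\eta,f^\#$ correspond to $e\otimes e$, the identity and $e$. We use the same letters for the maps they induce on fibers.

A *representation* is a family of finitely generated graded $A_n(x)$-modules $W_x$, one for each closed point, together with graded $A_n(y)$-linear maps $\rho_{x,y}:W_y\to B_{x,y}\otimes_xW_x$ satisfying
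$$(e\otimes1)\rho_{x,x}=1,\qquad(\Delta\otimes1)\rho_{x,z}=(1\otimes\rho_{x,y})\rho_{y,z}.\tag{4.1}$$
By flatness, representations form an abelian category. The fibers of any $M\in\mathsf T$, with the fibers of the $\rho_x$, form a representation.

**Proposition 4.1.** *This is an equivalence from $\mathsf T$ to the category of representations.*

*Proof.* Fix $x$. We first show that the exact functor $W\mapsto W_x$ is faithful. If $W_x=0$, then (4.1) for the triple $(y,x,y)$ shows that the composite
$$W_y\to B_{y,y}\otimes_yW_y\to B_{x,y}\otimes_xB_{y,x}\otimes_yW_y$$
vanishes. The first map is split injective. The second is a fiber of the monomorphism $\rho_x$ for the object $P_y\otimes_yW_y$. Hence $W_y=0$.

By the Barr–Beck theorem, $M\mapsto M_x$ identifies $\mathsf T$ with the finitely generated comodules over the comonad $B_{x,x}\otimes_x-$. Together with the first step, this shows that our functor is fully faithful.

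Given a representation $W$, let $M$ be the object corresponding to the comodule $W_x$. It is the equalizer of
$$P_x\otimes_xW_x\rightrightarrows P_x\otimes_xB_{x,x}\otimes_xW_x.\tag{4.2}$$
By (4.1), the $\rho_{x,y}$ define a morphism of representations $W\to(M_y)_y$. It is an isomorphism at $x$, and hence an isomorphism by the first step. ∎

The operations on $\mathsf T$ can be expressed in these terms. For flat $M,M'$, property (U) gives
$$\rho_x^{M\otimes M'}=(\mu\otimes1)(\rho_x^M\otimes\rho_x^{M'}),\qquad\rho_y^{f^*M}=(f^\#\otimes1)\,f^*\rho^M_{f(y)}.\tag{4.3}$$
The coaction of the unit object is $\eta$. For a component of $D$ through $x$, naturality of the residue gives
$$\mathrm{Res}_x^M=\big((e\circ\mathrm{Res}_x^{P_x})\otimes1\big)\rho_{x,x}.\tag{4.4}$$

### 4.2. A cellular complex for cohomology

We use Jouanolou's trick. Embed $\bar X$ in $\mathbb P^N$, and let $\bar Z_d=\bar X\times(\mathbb P^N)^\vee$, of dimension $d$. Take as boundary the union of $D\times(\mathbb P^N)^\vee$ and the incidence divisor. The latter is ample, so the interior $Z_d$ is affine.

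Locally over $\bar X$, this pair is the product of $(\bar X,D)$ with $(\mathbb P^N,H)$, for a hyperplane $H$. Since $H^q(\mathbb P^N,\Omega^p(\log H))=0$ for $(p,q)\ne(0,0)$, pullback to $\bar Z_d$ preserves the cohomology of objects of $\mathsf I$.

Cut by general hyperplanes over $k$ to get $\bar Z_d\supset\dots\supset\bar Z_0\supset\bar Z_{-1}=\emptyset$. The complex varieties $Z_j$ are affine. By the Lefschetz theorem [GM88, Part II, §§1.2 and 5.1], the pair $(Z_j,Z_{j-1})$ is $(j-1)$-connected. So for every local system $L$,
$$H^i(Z_j,Z_{j-1};L)=0\qquad(i\ne j).\tag{4.5}$$

For $M\in\mathsf I$, define relative cohomology as the hypercohomology of the kernel of the restriction from the logarithmic complex of $M$ on $\bar Z_j$ to that on $\bar Z_{j-1}$. Let $K^j(M)$ be the group in cohomological degree $j$. The connecting maps make $K^\bullet(M)$ a complex.

**Lemma 4.2.** *Each $K^j$ is exact, and $K^\bullet(M)$ computes $H^\bullet(M)$. The modules $K^j_x=K^j(P_x)$ are flat, and $K^j(M)$ is the equalizer of*
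$$K^j_x\otimes_xM_x\rightrightarrows K^j_x\otimes_xB_{x,x}\otimes_xM_x.\tag{4.6}$$
*For $V\in\mathsf V$ we have $K^j(\mathrm{Rees}(\bar V)/t^n)=\mathrm{Rees}\big(H^j(Z_j,Z_{j-1};V)\big)/t^n$.*

*Proof.* If $M$ is simple, then $M_{\mathbb C}=\mathrm{gr}_F\bar V$. Its relative cohomology vanishes outside degree $j$ by Theorem 2.3(2) and (4.5). This vanishing passes to extensions and unions, and gives the first sentence.

Since $K^j$ is exact and commutes with direct sums, $K^j(P_x\otimes_xW)=K^j_x\otimes_xW$. This is exact in $W$, so $K^j_x$ is flat. Applying $K^j$ to (4.2) gives (4.6).

By Theorem 2.3(2), the relative cohomology of $\mathrm{Rees}(\bar V)$ is the Rees module of that of $V$. It has no $t$-torsion, which gives the last assertion. ∎

### 4.3. Trivialization and descent

By a *structure* over $A_n$ we mean a family of flat graded $A_n$-modules $S_\alpha$, with a family of homogeneous $A_n$-linear maps between finite tensor products of them. The empty product is allowed. A *trivialization* is a family of graded isomorphisms $(S_\alpha/t)\otimes_kA_n\simeq S_\alpha$ which reduce to the identity and intertwine all the maps.

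Let $\mathcal S_n^\epsilon$ be the structure with modules $A_n(x)$, $B_{x,y}$ and $K^j_x$, for all closed points of all pairs over $k$, taking one pair in each isomorphism class. Its maps are:

- the unit $A_n\to A_n(x)$, and multiplication by elements of the residue fields;
- $e$, and the fibers of $\Delta$, $\mu$, $\eta$ and all $f^\#$;
- the residues on $B_{x,x}$;
- the maps $K^j(\Delta)$, and the differentials of $K^\bullet_x$.

Here a tensor product over $A_n(y)$ is regarded as a direct summand of the tensor product over $A_n$, using the diagonal idempotent of $\kappa(y)\otimes_k\kappa(y)$.

By Proposition 3.4, (U) and Lemma 4.2, we have $\mathcal S_{n+1}^\epsilon/t^n=\mathcal S_n^\epsilon$. The structure $\mathcal S_1$ is independent of $\epsilon$, and $\mathcal S_n^0=\mathcal S_1\otimes_kA_n$. So a trivialization of $\mathcal S_n^1$ is an isomorphism $\mathcal S_n^0\simeq\mathcal S_n^1$.

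**Proposition 4.3.** *The Hodge gradings trivialize $\mathcal S_n^1\otimes_k\mathbb C$.*

*Proof.* By Proposition 3.4 and Lemma 4.2, each module of this structure is a finite sum of modules $\mathrm{Rees}(H)/t^n$. Here $H$ is one of the ind-mixed Hodge structures
$$\mathbb C(0),\qquad(\mathcal P_\xi)_{\xi'},\qquad H^j(Z_j,Z_{j-1};\mathcal P_\xi).$$
The Hodge grading gives $\mathrm{Rees}(H)\simeq\mathrm{gr}_FH\otimes\mathbb C[t]$. It remains to show that every structure map is induced by homogeneous maps of the spaces $H$.

Elements of the residue fields act on the summands by scalars. The units, the map $e$ and the differentials are morphisms of mixed Hodge structures. The residues are homogeneous by Lemma 2.5(1).

Each of $\Delta,\mu,\eta,f^\#$ is defined by (U). After complexification, its source is a sum of objects $\mathrm{Rees}(\bar V)/t^n$, with $V$ an ind-object of $\mathsf V$. The prescribed map on the fiber is induced by degree zero maps $V_\xi\to H$; for $f^\#$ this uses Lemma 2.5(2).

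By Proposition 3.1(1), such a map comes from a degree zero map of local systems $V\to\mathcal P_\xi\otimes H$. By Lemma 2.5, the latter is homogeneous on all fibers and cohomology groups. In particular it preserves $F$, and so induces a map of Rees modules. By the uniqueness in (U), this is the structure map in question. ∎

**Lemma 4.4.** *Let $(\mathcal S_n)$ be structures over the rings $A_n$ with $\mathcal S_{n+1}/t^n=\mathcal S_n$. If every $\mathcal S_n\otimes_k\mathbb C$ has a trivialization, then the $\mathcal S_n$ have compatible trivializations over $k$.*

*Proof.* We show that every trivialization $\tau$ of $\mathcal S_n$ lifts to $\mathcal S_{n+1}$.

*There is a lift over $\mathbb C$.* Choose a trivialization $\sigma$ of $\mathcal S_{n+1}\otimes\mathbb C$. Modulo $t^n$, the map $\sigma^{-1}\tau$ is an automorphism of the constant structure which reduces to the identity. Write
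$$\log(\sigma^{-1}\tau)=\sum_{i=1}^{n-1}t^i\delta_i.$$
The constant structure maps do not involve $t$. So each $\delta_i$, extended to tensor products by the Leibniz rule, commutes with them. Therefore $\exp(\sum t^i\delta_i)$ is also an automorphism modulo $t^{n+1}$, and $\sigma\exp(\sum t^i\delta_i)$ lifts $\tau$.

*There is a lift over $k$.* Choose graded module isomorphisms $\tilde\tau$ over $k$ which lift $\tau$, ignoring the structure maps. By flatness, every such lift is $\tilde\tau+t^nh$, where $h=(h_\alpha)$ and $h_\alpha$ is an endomorphism of $S_\alpha/t$ of degree $n$. Since $t^{2n}=0$ in $A_{n+1}$, this lift respects a structure map $m$ exactly when
$$\bar m\circ h-h\circ\bar m=c_m.\tag{4.7}$$
Here $\bar m$ is the reduction of $m$ modulo $t$, and $h$ acts on tensor products by the Leibniz rule. The map $c_m$ is defined over $k$ and measures the failure of $\tilde\tau$ to respect $m$.

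By the first step, the system (4.7) has a solution $h_\alpha:S_\alpha/t\to(S_\alpha/t)\otimes_k\mathbb C$. Let $r:\mathbb C\to k$ be $k$-linear with $r(1)=1$. Then the maps $(1\otimes r)h_\alpha$ solve the whole system over $k$. ∎

Proposition 4.3 and Lemma 4.4 give the main result of this section.

**Theorem 4.5.** *There are compatible isomorphisms $\tau_n:\mathcal S_n^0\simeq\mathcal S_n^1$ over $k$, with $\tau_1$ the identity.*

## 5. Construction of the equivalence and its properties

### 5.1. The truncated equivalences and algebraization

Fix the $\tau_n$. They are linear over all residue fields, and are the identity on $A_n(x)$. So they identify the representations for $\epsilon=0$ and $\epsilon=1$ without changing the modules $W_x$. Proposition 4.1 gives equivalences
$$\Phi_n:\mathsf T_n^1\to\mathsf T_n^0,$$
with natural isomorphisms $\iota_x:M_x\simeq\Phi_n(M)_x$. We take $\Phi_1$ to be the identity.

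**Proposition 5.1.** *The $\Phi_n$ commute with reduction modulo powers of $t$ and with shifts of the grading. They preserve and reflect flatness. On flat objects they commute with tensor products, the unit and pullbacks. All these identifications are compatible with the $\iota_x$.*

*Moreover, the $\iota_x$ preserve residues. There are natural isomorphisms of graded $A_n$-modules $H^i(M)\simeq H^i(\Phi_nM)$, compatible with reductions and shifts.*

*Proof.* Reductions and shifts of a representation are formed on the $W_x$. Flatness means $\ker t=\mathrm{im}\,t^{n-1}$, which can be checked on a fiber. The remaining operations are expressed by (4.3), (4.4) and (4.6) in terms of maps which $\tau_n$ respects. ∎

**Lemma 5.2.** *The functor $(E,F)\mapsto(\mathrm{Rees}(E)/t^n)_n$ is an equivalence between*

- *bundles with an $\epsilon$-connection and a gr-semistable filtration, with filtered maps, and*
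- *systems of flat objects $M_n\in\mathsf T_n^\epsilon$ with isomorphisms $M_{n+1}/t^n\simeq M_n$.*

*Proof.* Suppose that $M_1$ lies in degrees $[a,b]$. The kernel of $M_{n+1}\to M_n$ lies in degrees at most $b-n$. So each $M_n^p$ stabilizes to a sheaf $M^p$, and $M=\bigoplus M^p$ satisfies $M/t^n=M_n$.

By flatness, $t:M^{p+1}\to M^p$ is injective, with cokernel the vector bundle $M_1^p$. It is bijective for $p<a$, and $M^p=0$ for $p>b$. Hence $M$ is the Rees module of a filtration of $E=M^a$ by subbundles. The operator $t^{-1}\nabla$ is a Griffiths transverse $\epsilon$-connection on $E$, with associated graded $M_1$. Morphisms stabilize in each degree in the same way. ∎

### 5.2. Proof of Theorem 1.1

*Construction on objects.* By Proposition 5.1 and Lemma 5.2, the $\Phi_n$ define an equivalence $(E,F)\mapsto\Phi(E,F)$ of the filtered categories. The $\iota_x$ become filtered isomorphisms $E_x\simeq\Phi(E,F)_x$. This equivalence commutes with tensor products, pullbacks and shifts of the filtration. It preserves residues. Since $\Phi_1$ is the identity, it also preserves the associated graded.

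*Construction on morphisms.* Let $u:E\to E'$ be horizontal but not necessarily filtered. For large $m$, it is filtered as a map $(E,F^\bullet)\to(E',F'^{\,\bullet-m})$. So it gives a map of Higgs bundles $\Phi(E,F)\to\Phi(E',F')$ whose fibers are $\iota_xu_x\iota_x^{-1}$. This description shows that the map is independent of $m$, linear in $u$, and compatible with composition.

The same argument applies to the inverse equivalence. Hence we get a bijection
$$\mathrm{Hom}_{\mathsf{Conn}}(E,E')\simeq\mathrm{Hom}_{\mathsf{Higgs}}\big(\Phi(E,F),\Phi(E',F')\big).$$
Taking $u=\mathrm{id}_E$ shows that the Higgs bundle $\Phi(E,F)$, with its $\iota_x$, is independent of $F$ up to a unique isomorphism. Call it $\Phi(E)$.

*Proof of equivalence.* By Lemma 2.2, every object on either side has a gr-semistable filtration. So $\Phi$ is defined on all of $\mathsf{Conn}(\bar X,D)$, and is fully faithful and essentially surjective. Exactness and the axioms of a tensor functor can be checked on fibers. Properties (1), (2) and (4) follow from the filtered equivalence.

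*Cohomology.* In a fixed degree $p$, the group $H^i(\mathrm{Rees}(E))$ agrees with $H^i(\mathrm{Rees}(E)/t^n)$ for large $n$. So Proposition 5.1 gives natural isomorphisms of graded $k[t]$-modules
$$H^i(\mathrm{Rees}(E))\simeq H^i(\mathrm{Rees}(\Phi E)),$$
compatible with shifts. In degree $p\ll0$, the two sides are $H^i(E)$ and $H^i(\Phi E)$. This proves (3).

*The case $k=\mathbb C$.* Take the trivializations of Proposition 4.3. Two choices of local equations at $x$ give two versions of $\mathcal P_x$. By Lemma 2.5(1) and Proposition 3.1(1), the canonical isomorphism of their local systems has degree zero. So the trivializations of the $B_{x,y}$, and hence $\Phi$, involve no choice.

Every variation $V$ now lies in $\mathsf V$. As in Proposition 4.3, its coaction is induced by a degree zero map $V\to\mathcal P_x\otimes V_x$. The Hodge gradings therefore identify its representation with that of $\mathrm{gr}_F\bar V\otimes A_n$. Thus $\Phi(\bar V)\simeq\mathrm{gr}_F\bar V$. ∎

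### 5.3. Proofs of the corollaries

*Proof of Corollary 1.2.* By Lemma 2.2 and Corollary 2.4, $\mathsf{Higgs}(\bar X,D)$ is Tannakian with fiber functor at $x$. Part (1) is then Tannaka duality applied to $(\Phi,\iota_x)$.

For a finite extension $L/k$, the components of $(\bar X_L,D_L)$ are pairs over $k$. Every $k$-embedding $L\to L'$ induces morphisms of pairs. So (2) follows from Theorem 1.1(1) by passing to the limit over $L$.

A logarithmic flat bundle with nilpotent residues has vanishing Chern classes [EV86, Appendix B]. Its saturated invariant subsheaves have degree zero by the residue formula, so it is semistable. Now (3) follows from Theorem 1.1(2). ∎

*Proof of Corollary 1.3.* Give the Higgs bundle $(E,0)$ the trivial filtration. By Theorem 1.1(4), the flat bundle $\Phi^{-1}(E,0)$ has underlying bundle $E$, naturally and compatibly with tensor products and pullbacks. By Theorem 1.1(3), its $i$-th cohomology has dimension $\sum_{p+q=i}\dim H^q(\bar X,E\otimes\Omega^p)$. This is degeneration. ∎

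### 5.4. Transcendental extensions

The restriction to algebraic extensions in Corollary 1.2(2) cannot be removed.

**Proposition 5.3.** *Let $\bar X$ be an elliptic curve over $k$, and $D=\emptyset$. There is no family of tensor equivalences $\mathsf{Conn}(\bar X_K)\simeq\mathsf{Higgs}(\bar X_K)$, for $K/k$ finitely generated, which commutes with all $k$-embeddings $K\to K'$.*

*Proof.* Let $J=\mathrm{Pic}^0(\bar X)$, and let $J^\natural$ be the algebraic group of line bundles with connection. Restricting such a family to invertible objects would give injective homomorphisms $J(K)\to J^\natural(K)$, natural in $K$.

The image of the generic point is a nonzero rational map $s:J\dashrightarrow J^\natural$. Naturality for the two projections and the sum $J\times J\to J$ gives $s(a+b)=s(a)+s(b)$. So $s$ extends to a nonzero homomorphism. This is impossible, since $J^\natural(\mathbb C)\simeq(\mathbb C^\times)^2$ contains no compact curve. ∎

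## References

[BBT24] B. Bakker, Y. Brunebarbe, J. Tsimerman, *The linear Shafarevich conjecture for quasiprojective varieties and algebraicity of Shafarevich morphisms*, arXiv:2408.16441.

[BK09] J.-B. Bost, K. Künnemann, *Hermitian vector bundles and extension groups on arithmetic schemes II. The arithmetic Atiyah extension*, Astérisque 327 (2009).

[Cao19] J. Cao, *Albanese maps of projective manifolds with nef anticanonical bundles*, Ann. Sci. Éc. Norm. Supér. 52 (2019).

[Cor88] K. Corlette, *Flat $G$-bundles with canonical metrics*, J. Differential Geom. 28 (1988).

[CW19] B. Collier, R. Wentworth, *Conformal limits and the Białynicki-Birula stratification of the space of $\lambda$-connections*, Adv. Math. 350 (2019).

[DE22] M. D'Addezio, H. Esnault, *On the universal extensions in Tannakian categories*, Int. Math. Res. Not. (2022).

[Del87] P. Deligne, *Un théorème de finitude pour la monodromie*, Progr. Math. 67 (1987).

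[Del97] P. Deligne, *Local behavior of Hodge structures at infinity*, in Mirror Symmetry II, AMS/IP (1997).

[EV86] H. Esnault, E. Viehweg, *Logarithmic de Rham complexes and vanishing theorems*, Invent. Math. 86 (1986).

[FFS14] O. Fujino, T. Fujisawa, M. Saito, *Some remarks on the semipositivity theorems*, Publ. RIMS 50 (2014).

[GM88] M. Goresky, R. MacPherson, *Stratified Morse Theory*, Springer (1988).

[Hai98] R. Hain, *The Hodge de Rham theory of relative Malcev completion*, Ann. Sci. Éc. Norm. Supér. 31 (1998).

[Kas86] M. Kashiwara, *A study of variation of mixed Hodge structure*, Publ. RIMS 22 (1986).

[Lan14] A. Langer, *Semistable modules over Lie algebroids in positive characteristic*, Doc. Math. 19 (2014).

[Lan22] A. Langer, *Nearby cycles and semipositivity in positive characteristic*, J. Eur. Math. Soc. 24 (2022); numbering as in arXiv:1902.05745.

[LSYZ13] G. Lan, M. Sheng, Y. Yang, K. Zuo, *Semistable Higgs bundles of small ranks are strongly Higgs semistable*, arXiv:1311.2405.

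[Moc06] T. Mochizuki, *Kobayashi–Hitchin correspondence for tame harmonic bundles and an application*, Astérisque 309 (2006).

[Moc09] T. Mochizuki, *Kobayashi–Hitchin correspondence for tame harmonic bundles II*, Geom. Topol. 13 (2009).

[Rin76] C. M. Ringel, *Representations of $K$-species and bimodules*, J. Algebra 41 (1976).

[Sai90] M. Saito, *Mixed Hodge modules*, Publ. RIMS 26 (1990).

[Sim90] C. Simpson, *Harmonic bundles on noncompact curves*, J. Amer. Math. Soc. 3 (1990).

[Sim92] C. Simpson, *Higgs bundles and local systems*, Publ. Math. IHÉS 75 (1992).

[Sim97] C. Simpson, *The Hodge filtration on nonabelian cohomology*, Proc. Sympos. Pure Math. 62, Part 2 (1997).

[Sim10] C. Simpson, *Iterated destabilizing modifications for vector bundles with connection*, Contemp. Math. 522 (2010).

[Sul77] D. Sullivan, *Infinitesimal computations in topology*, Publ. Math. IHÉS 47 (1977).

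[SZ85] J. Steenbrink, S. Zucker, *Variation of mixed Hodge structure I*, Invent. Math. 80 (1985).

[Tra26a] Q. A. Tran, *On the nilpotent residue non-abelian Hodge correspondence for higher-dimensional quasiprojective varieties*, arXiv:2601.15553.

[Tra26b] Q. A. Tran, *The non-abelian Hodge correspondence for extensions on quasi-projective curves*, arXiv:2609.26896.
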